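\documentclass[review]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}

\title{The number of rounds needed to count cycles in breakpoint graphs and in unions of two perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the \emph{gap cycle counting} problem, two players each hold a perfect matching on $2n$ points, and must decide whether the cycles of the union all have length $k$ or all have length $2k$. Verbin and Yu introduced it in 2011 while studying the sorting by reversals problem, and conjectured that it stays hard until the amount of interaction is proportional to $k$. Lower bounds for protocols were known only up to $O(\log k)$ rounds, and the optimal trade-off only for streaming algorithms and a noisy variant of the problem. We prove that $r$ rounds require messages of $n^{1-O(r/k)}/\mathrm{poly}(r,\log n)$ bits, which is optimal up to the constant in the exponent and the last factor. The bound holds for \emph{any} two cycle types with no cycle shorter than $k$, one of which may be a hamiltonian cycle. It also holds for bipartite matchings, under a parity condition that is necessary. Finally, we show that estimating the signed reversal, double cut-and-join or block-interchange distance of a permutation of $N$ elements within $\varepsilon N$ in $p$ passes requires $N^{1-O(p\varepsilon)}/\mathrm{poly}(p,\log N)$ bits of memory.
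\end{abstract}

\maketitle

\section{Introduction}

Many distances used in comparative genomics are computed by counting the cycles of one graph, the \emph{breakpoint graph} of Bafna and Pevzner~\cite{bafna}. This graph is the union of two perfect matchings, each recording which gene extremities are adjacent in one of the two genomes. Counting its cycles takes linear time when both matchings are in memory.

The task changes in nature when the matchings are held by two different parties, or arrive as a stream too long to be stored. One can still follow a cycle, but each step then costs a round of communication or a pass over the data. Verbin and Yu~\cite{verbin} isolated this difficulty in the \emph{gap cycle counting} problem, which asks whether the cycles all have length $k$ or all have length $2k$. They proved a nearly linear lower bound for a single message, and deduced one for estimating the reversal distance in a single pass. Their method has since been used for maximum cuts, maximum matchings, matrix rank and property testing (see~\cite{aksy} for an account). They also conjectured that a polynomial lower bound survives until the number of passes is proportional to $k$.

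The first progress was made by Assadi, Kol, Saxena and Yu~\cite{aksy}, whose lower bound for two-party protocols is meaningful up to $O(\log k)$ rounds. Assadi and N~\cite{assadi-n} then obtained the right trade-off between passes and memory, but for a \emph{noisy} variant, in which a constant fraction of the vertices lie on additional paths. Their proof rests on an XOR lemma that is specific to streams. To the best of our knowledge, the exponential gap between $\log k$ and $k$ rounds has remained open for protocols, and no bound beyond that of~\cite{aksy} has been given for the original problem.

Our reduction has features in common with the way in which Grusea and Labarre~\cite{grusea} enumerated signed permutations by their number of cycles. They replace permutations with arbitrary perfect matchings, which can be relabelled freely, and recover the constraint they need by asking that the union with a further matching be hamiltonian. We use the freedom of relabelling to change a cycle type one merge at a time. We use hamiltonicity with a further matching to close up the decoys that hide this merge, in such a way that their random state leaves the cycle type untouched. Their criterion later turns our matchings back into permutations. The zonal polynomial formulas of~\cite{grusea} will not be needed.

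In this work, we prove that an $r$-round protocol which distinguishes any two cycle types with no cycle shorter than $k$ needs messages of $n^{1-O(r/k)}/\mathrm{poly}(r,\log n)$ bits. This establishes the conjectured linear dependence on $k$, without noise and already for two-party protocols. We give an upper bound of the same form, although we do not determine the constant in the exponent. Finally, we derive lower bounds on the memory needed to estimate three rearrangement distances in several passes.

\section{Notations and definitions}

We write $[w]=\{1,\ldots,w\}$, take logarithms in base $2$, and assume $n\geq 2$. The number of cycles of a $2$-regular graph $G$ is denoted by $c(G)$.

\begin{definition}
A \emph{configuration} is an ordered pair $(\alpha,\beta)$ of perfect matchings of $\{0,1,\ldots,2n-1\}$. The \emph{length} of a cycle of $\alpha\cup\beta$ is half its number of edges, and the \emph{type} of the configuration is the partition of $n$ formed by these lengths. A configuration is \emph{unsigned} if each of its edges joins an even point to an odd point.
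\end{definition}

We write $\D^\pm_\lambda$ for the uniform distribution on all configurations of type $\lambda$, and $\D_\lambda$ for the uniform distribution on the unsigned ones. We refer to these settings as the \emph{signed case} and the \emph{unsigned case}. The following observation is the relabelling argument of~\cite[Lemma 5.2]{grusea}.

\begin{lemma}\label{relabel}
A uniformly random relabelling of the points of a fixed configuration of type $\lambda$ has law $\D_\lambda^\pm$. If the configuration is unsigned and the relabelling is uniform among those that preserve parity, the result has law $\D_\lambda$.
\end{lemma}
\begin{proof}
Two configurations of the same type can be mapped onto each other cycle by cycle, sending $\alpha$ to $\alpha$ and $\beta$ to $\beta$. In the unsigned case, we start each cycle at an even point. Both group actions are therefore transitive.
\end{proof}

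\begin{definition}
In an \emph{$(r,s)$-protocol}, where $r,s\geq1$, Alice and Bob share public random coins and take turns sending a total of $r$ messages of $s$ bits each. Either player may start. The \emph{transcript} consists of the coins and the messages, and it determines the output. The \emph{advantage} of the protocol between two input distributions is the total variation distance between the two laws of the transcript.
\end{definition}

A protocol that may compute its output from the input of the last receiver fits this definition after one more round. An algorithm that makes $p$ passes over Alice's input followed by Bob's, with $s$ bits of memory, yields a $(2p,s)$-protocol: the players exchange the memory $2p-1$ times, and Bob announces the answer.

We let $S^\pm_N$ denote the group of signed permutations of $N$ elements, and call a permutation \emph{unsigned} if all its signs are positive.

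\begin{definition}
Given $\pi\in S^\pm_N$, replace each entry $+j$ with $2j-1,2j$ and each entry $-j$ with $2j,2j-1$. Prepend $0$ and append $2N+1$ to obtain a sequence $\pi'_0,\ldots,\pi'_{2N+1}$. The \emph{breakpoint graph} $BG(\pi)$ is the union of the \emph{black edges} $\{\pi'_{2i},\pi'_{2i+1}\}$ and of the set $\delta_G$ of \emph{grey edges} $\{2i,2i+1\}$, for $0\leq i\leq N$. We also set $\overline{\delta_G}=\{\{2j-1,2j\}\mid j\in[N]\}\cup\{\{0,2N+1\}\}$.
\end{definition}

\begin{lemma}\label{hamiltonian}
\cite[Lemma 5.1]{grusea} A perfect matching $\delta$ of $\{0,\ldots,2N+1\}$ is the set of black edges of some $\pi\in S_N^\pm$ if and only if $\delta\cup\overline{\delta_G}$ is hamiltonian. The sequence $\pi'$ is then read by following this cycle from $0$, starting with an edge of $\delta$.
\end{lemma}

If every edge of $\delta$ joins an even point to an odd point, then each pair $\{2j-1,2j\}$ is entered at its odd end, so $\pi$ is unsigned.

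\section{Gap cycle counting}

From now on, Alice holds $\alpha$ and Bob holds $\beta$.

\begin{definition}
A protocol \emph{distinguishes} two types $\lambda$ and $\mu$ if it outputs the correct type with probability at least $2/3$ on every configuration of either type. \emph{Gap cycle counting} is the case $\lambda=(k^{n/k})$ and $\mu=((2k)^{n/2k})$, where exponents denote multiplicities. The \emph{one-or-many cycles} problem of~\cite{aksy} is the case $\lambda=(k^{n/k})$ and $\mu=(n)$.
\end{definition}

Such a protocol has advantage at least $1/3$ between the corresponding uniform distributions. Table~\ref{tab:known} summarises the known lower bounds. When the gap is removed, deciding whether the union is hamiltonian is hard for any number of rounds, and has been studied through the rank of the associated matrix~\cite{raz,curticapean}. Such arguments do not take rounds into account, and so cannot apply here: following one cycle solves both problems above with $k+1$ messages of $O(\log n)$ bits.

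\begin{table}[htbp]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Source} & \textbf{Setting} & \textbf{Lower bound}\\
\hline
\cite{verbin} & one message & $n^{1-O(1/k)}$\\
\cite{aksy} & $r$ rounds & $n^{1-k^{-\Omega(1/r)}}$\\
\cite{assadi-n} & $r$ passes, noisy variant & $n^{1-O(r/k)}$\\
Corollary~\ref{size} & $r$ rounds, any two types & $n^{1-O(r/k)}$\\
\hline
\end{tabular}
\caption{Lower bounds for fixed $k$ and $r$, with logarithmic factors omitted.}
\label{tab:known}
\end{table}

\begin{remark}\label{parity}
In the unsigned case, $\alpha$ and $\beta$ are bijections from the even points to the odd points, and $c(\alpha\cup\beta)$ is the number of cycles of $\beta^{-1}\circ\alpha$. Its parity is therefore determined by one bit from each player. A lower bound in that case must assume that the numbers of parts of $\lambda$ and $\mu$ have the same parity.
\end{remark}

In the next section, we show that one sign in a product of signed permutations is extremely hard to predict. In Section~\ref{sec:types}, we make that sign control a single merge of cycles.

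\section{A lower bound for products of signed permutations}\label{sec:chains}

\subsection{Preliminaries}

Throughout this section, $r,s,m,w$ are positive integers, and we set
\begin{equation}\label{parameters}
\begin{gathered}
t=2m(r+1)-1,\qquad q=r(s+2)+2t\log w,\\
b=q\log(2w),\qquad \xi=12(r+1)^3\sqrt{b/w}.
\end{gathered}
\end{equation}
We assume that $\xi\leq1/2$. In particular, $3\leq t\leq q\leq b\leq w$ and $w>6$.

\begin{definition}
A \emph{chain} is a sequence $g_1,\ldots,g_t$ of elements of $S_w^\pm$, called its \emph{layers}. We write $g_i(u)=x_i(u)\pi_i(u)$, where $x_i(u)=\pm1$ and $\pi_i$ is a permutation of $[w]$. Alice holds the odd layers and Bob holds the even layers. For $u\in[w]$, we let $Z_u$ be the sign of $(g_t\circ\cdots\circ g_1)(u)$.
\end{definition}

Note that the first and last layers both belong to Alice. Predicting $Z_1$ for a uniform random chain is a variant of \emph{pointer chasing}~\cite{nisan}, and multiplying signs along a path is the device used in~\cite{assadi-n}. We will need an advantage that decays like the $m$-th power of a small quantity, since it has to be summed over about $n/k$ merges. The general XOR lemma for bounded-round protocols of Yu~\cite{yu} gains a constant factor per copy, which is not enough when $k$ is constant.

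We will use the following inequality of Bonami~\cite{bonami}, see also~\cite[Theorem 9.21]{odonnell}. Its use for problems of this kind goes back to Gavinsky et al.~\cite{gavinsky}.

\begin{lemma}\label{bonami}
\cite{bonami} If $\Phi$ is a multilinear polynomial of degree at most $d$ in independent uniform signs and $b\geq2$, then $(\E|\Phi|^b)^{1/b}\leq b^{d/2}(\E\,\Phi^2)^{1/2}$.
\end{lemma}

\subsection{Refining a protocol}

An \emph{arc} is a triple $(i,u,v)\in[t]\times[w]\times[w]$. It belongs to the owner of layer $i$, whose input \emph{contains} it if $\pi_i(u)=v$.

\begin{definition}
Let $A$ be a nonempty set of inputs of one player, all of which contain a set $R$ of arcs. The pair $(A,R)$ is \emph{spread} if every set $T$ of arcs of that player which is disjoint from $R$ is contained in at most $(6/w)^{|T|}|A|$ elements of $A$.
\end{definition}

We have $w(w-1)\cdots(w-j+1)\geq(w!)^{j/w}\geq(w/e)^j$ for $0\leq j\leq w$. A uniform input of either player therefore satisfies
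\begin{equation}\label{uniform}
\Prob(\text{the input contains }T)\leq(e/w)^{|T|}.
\end{equation}
In particular, the set of all inputs is spread with $R=\emptyset$.

The next lemma is the density-restoring partition of G\"o\"os, Pitassi and Watson~\cite{goos}. Such partitions were applied to pointer chasing by Mao, Yang and Zhang~\cite{mao}, and to matchings by Fei, Minzer and Wang~\cite{fei}.

\begin{lemma}\label{partition}
Let $A$ be a nonempty set of inputs that all contain $R$. There are a partition of $A$ into parts $A_j$, sets of arcs $T_j$ disjoint from $R$, and numbers $\phi_j\in(0,1]$ such that each $(A_j,R\cup T_j)$ is spread,
\[
|A_j|\geq\phi_j(6/w)^{|T_j|}|A|\qquad\text{and}\qquad\sum_j\frac{|A_j|}{|A|}\,\phi_j^{-1/2}\leq2.
\]
\end{lemma}
\begin{proof}
Set $U_1=A$. While $U_j$ is nonempty, choose $T_j$ maximal under inclusion among the sets $T$ that are disjoint from $R$ and are contained in at least $(6/w)^{|T|}|U_j|$ elements of $U_j$. The empty set qualifies, so $T_j$ exists. Let $A_j$ consist of the elements of $U_j$ that contain $T_j$, and set $U_{j+1}=U_j\setminus A_j$ and $\phi_j=|U_j|/|A|$.

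If a set $T$ showed that $(A_j,R\cup T_j)$ is not spread, then $T_j\cup T$ would contradict the maximality of $T_j$. The first inequality holds by construction. The sum equals $\sum_j(\phi_j-\phi_{j+1})\phi_j^{-1/2}$, which is at most $\int_0^1\phi^{-1/2}\,d\phi=2$.
\end{proof}

Fix a deterministic $(r,s)$-protocol, run on a uniform chain. We \emph{refine} it by maintaining a spread pair for each player, starting from the set of all inputs and the empty set of arcs. In each round, the speaker first sends the original message, and his or her set of inputs shrinks to those consistent with it. The speaker then applies Lemma~\ref{partition} to this smaller set, and announces the part $A_j$ that contains the actual input. We say that the arcs of $T_j$ are \emph{revealed} in that round.

The \emph{history} is everything announced so far. Conditionally on it, the two inputs are independent and uniform on the two current sets, both of which are spread. We keep the revealed arcs of both players in a single list, ordered by round, and lexicographically within a round.

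Let $X$ be the set of all inputs of Alice, and let $A$ and $B$ be the final sets of the two players. A complete history is \emph{good} if it reveals at most $q$ arcs and $|A|\geq2^{-b}|X|$.

\begin{lemma}\label{good}
The history is good with probability at least $1-w^{-t}$.
\end{lemma}
\begin{proof}
In a given round, let $\rho$ be the conditional probability of the original message that is sent, and let $\phi$ be the number attached to the announced part. Call $\log(1/(\rho\phi))$ the \emph{cost} of the round, and let $W$ be the total cost.

There are $2^s$ possible messages, so the conditional expectation of $\rho^{-1/2}$ is at most $2^{s/2}$. Given the message, that of $\phi^{-1/2}$ is at most $2$. Hence $\E\,2^{W/2}\leq2^{r(s+2)/2}$, and Markov's inequality gives $\Prob(W>q)\leq w^{-t}$.

Suppose that $W\leq q$. Let $R$ be the set of Alice's revealed arcs and $W_A$ the cost of her rounds. Lemma~\ref{partition} and Equation~\eqref{uniform} give
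\[
2^{-W_A}(6/w)^{|R|}\leq|A|/|X|\leq(e/w)^{|R|}.
\]
Since $6/e>2$, we obtain $|R|\leq W_A$, and then $|A|/|X|\geq(2w)^{-q}=2^{-b}$. The same argument bounds the number of Bob's revealed arcs by the cost of his rounds, so at most $W\leq q$ arcs are revealed in all.
\end{proof}

\subsection{Bounding the advantage}

A \emph{walk} is a sequence $\mathbf v=(v_0,\ldots,v_t)$ of elements of $[w]$ with $v_0=1$. Its $i$-th arc is $(i,v_{i-1},v_i)$. Define
\[
\chi_A(\mathbf v)=\prod_{i\text{ odd}}\one[\pi_i(v_{i-1})=v_i]\,x_i(v_{i-1}),
\]
and define $\chi_B(\mathbf v)$ in the same way using the even layers. Exactly one walk has all its arcs in the chain, so $Z_1=\sum_{\mathbf v}\chi_A(\mathbf v)\chi_B(\mathbf v)$. Writing $\E_A$ and $\E_B$ for averages over $A$ and $B$, we obtain
\begin{equation}\label{expansion}
\E(Z_1\mid\text{history})=\sum_{\mathbf v}\E_A\chi_A(\mathbf v)\;\E_B\chi_B(\mathbf v).
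\end{equation}
We will group the walks according to the order in which their arcs were revealed.

\begin{definition}
Fix a complete history. The \emph{time} of a revealed arc is the round in which it was revealed. An unrevealed arc has time $r+1$ if it belongs to Alice, and $r+2$ if it belongs to Bob. Let $\tau_1,\ldots,\tau_t$ be the times of the arcs of a walk, and set $\tau_0=\tau_{t+1}=\infty$. A position $i\in[t]$ is a \emph{valley} if $\tau_i<\min(\tau_{i-1},\tau_{i+1})$, and a \emph{peak} if $\tau_i>\max(\tau_{i-1},\tau_{i+1})$. A valley is \emph{free} if its arc is unrevealed. The \emph{shape} of the walk records the positions of its valleys and peaks, the time of each peak, and the set of free valleys.
\end{definition}

Consecutive arcs belong to different players, so their times differ. Valleys and peaks therefore alternate, starting and ending with a valley. Every position of time $r+2$ is a peak, because $t$ is odd. A free valley has time $r+1$, so any peak next to it in this alternation is in an adjacent position and has time $r+2$.

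\begin{lemma}\label{shapes}
Every walk has at least $m$ valleys, and there are at most $(2(r+1)^3)^d$ shapes with $d$ valleys.
\end{lemma}
\begin{proof}
Times are strictly monotone between a valley and a neighbouring peak, so their positions differ by at most $r+1$. Since $\tau_1,\tau_t\leq r+1$, the first valley is in position at most $r+1$, and the last one in position at least $t-r$. A walk with $d$ valleys thus satisfies
\[
t\leq(r+1)+(2d-2)(r+1)+r=2d(r+1)-1,
\]
which gives $d\geq m$. There are at most $(r+1)^{2d-1}$ choices for the positions, $(r+1)^{d-1}$ for the times of the peaks, and $2^d$ for the set of free valleys.
\end{proof}

The next lemma is the heart of the argument. A peak joins two pieces of the walk that were determined earlier, which costs a factor $6/w$. A valley offers only $q$ choices if it is revealed. If it is free, it offers $w$ choices, but their signs largely cancel.

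\begin{lemma}\label{oneshape}
Let $\sigma$ be a shape with $d$ valleys, and let $\Sigma_\sigma$ be the part of the sum in Equation~\eqref{expansion} that comes from walks of shape $\sigma$. Then
\[
\E\bigl(\one[\text{the history is good}]\;|\Sigma_\sigma|\bigr)\leq\frac{2w}{3}\left(6\sqrt{b/w}\right)^d.
\]
\end{lemma}
\begin{proof}
Let $I$ be the set of free valleys of $\sigma$, and let $n_\theta$ be its number of peaks of time $\theta$, so that $\sum_\theta n_\theta=d-1$. The \emph{address} of a walk of shape $\sigma$ records, for each valley $\ell\notin I$, the rank $j_\ell$ of its $\ell$-th arc in the list of revealed arcs. On good histories, all addresses lie in a fixed set of size at most $q^{d-|I|}$. We fix one such address, and let $\mathcal W$ be the set of walks with this shape and address. The set $\mathcal W$ depends on the history.

\begin{enumerate}
\item We first deal with the peaks of time at most $r+1$. Let $i$ be a peak of time $\theta\leq r+1$, and let $\ell<i<\ell'$ be its neighbouring valleys, neither of which is free. We say that $i$ is \emph{ready} if the following conditions hold after round $\theta-1$:
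\begin{itemize}
\item the list contains arcs of ranks $j_\ell$ and $j_{\ell'}$, and they lie in layers $\ell$ and $\ell'$;
\item following revealed arcs forwards from the first one leads to an arc $(i-1,\cdot,u)$, and following them backwards from the second one leads to an arc $(i+1,v,\cdot)$;
\item the arc $e_i=(i,u,v)$ has not been revealed.
\end{itemize}
The revealed arcs of a layer are part of a permutation. Whether $i$ is ready, and the arc $e_i$ if it is, are therefore determined by the first $\theta-1$ rounds.

For $\theta\leq r$, let $E_\theta$ be the event that every peak $i$ of time $\theta$ is ready and has its arc $e_i$ revealed in round $\theta$. Let $E_{r+1}$ be the event that every peak $i$ of time $r+1$ is ready and has its arc $e_i$ contained in Alice's input. In both cases, $n_\theta$ distinct unrevealed arcs that are fixed in advance must be contained in the input of a single player, whose set is spread. Hence
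\begin{equation}\label{peak}
\Prob(E_\theta\mid\text{the first }\theta-1\text{ rounds})\leq(6/w)^{n_\theta}\qquad(1\leq\theta\leq r+1).
\end{equation}
For $\theta\leq r$, the event $E_\theta$ is determined by the first $\theta$ rounds. It follows that $E=E_1\cap\cdots\cap E_r$ satisfies
\begin{equation}\label{peaks}
\Prob(E)\leq(6/w)^{n_1+\cdots+n_r}.
\end{equation}

In a walk of $\mathcal W$, all arcs in positions $\ell,\ldots,\ell'$ other than $i$ have time less than $\theta$. The peak $i$ is then ready, and $e_i$ is the $i$-th arc of the walk. Consequently, $\mathcal W$ is empty unless $E$ holds. Moreover, Alice's input can contain all the odd arcs of a walk of $\mathcal W$ only if $E_{r+1}$ holds.

\item We now fix a good history, and deal with the free valleys and the peaks of time $r+2$. Consider the function
\[
\Phi=\sum_{\mathbf v\in\mathcal W}\chi_A(\mathbf v)\,\E_B\chi_B(\mathbf v),
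\]
which is defined on the whole of $X$. The contribution of $\mathcal W$ to $\Sigma_\sigma$ is $\E_A\Phi$. Each walk of $\mathcal W$ has $n_{r+2}$ unrevealed arcs of Bob, whose set is spread, so $|\E_B\chi_B(\mathbf v)|\leq(6/w)^{n_{r+2}}$.

Fix all of Alice's permutations $\pi_i$, as well as her signs in the layers outside $I$. Then $\Phi$ is a linear combination of the $w^{|I|}$ monomials $\prod_{\ell\in I}x_\ell(u_\ell)$, where $u_\ell\in[w]$. We claim that at most one walk contributes to each monomial. Indeed, the address, the $u_\ell$ and Alice's permutations determine the arcs at all valleys. Every arc that is not at a peak is either given by one of Alice's permutations or is a revealed arc of Bob, so it is determined by either of its ends. We can therefore follow the walk from each valley in both directions, up to the neighbouring peaks or to the ends of the walk. No two peaks are adjacent and neither $1$ nor $t$ is a peak, so this determines every $v_i$.

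The sum of the squares of the coefficients is thus at most $w^{|I|}(6/w)^{2n_{r+2}}$. Applying Lemma~\ref{bonami} and averaging over the fixed data, we obtain
\[
(\E_X|\Phi|^b)^{1/b}\leq(bw)^{|I|/2}(6/w)^{n_{r+2}}.
\]
On $A$, the function $\Phi$ vanishes outside $E_{r+1}$. H\"older's inequality and Equation~\eqref{peak} give
\begin{align*}
|\E_A\Phi|&\leq(6/w)^{n_{r+1}(1-1/b)}\,(|X|/|A|)^{1/b}\,(\E_X|\Phi|^b)^{1/b}\\
&\leq4\,(6/w)^{n_{r+1}+n_{r+2}}\,(bw)^{|I|/2},
\end{align*}
where we have used $|X|/|A|\leq2^b$ and $w^{n_{r+1}}\leq w^t\leq2^b$.
\end{enumerate}

Together with Equation~\eqref{peaks}, this shows that each address contributes at most $4(6/w)^{d-1}(bw)^{|I|/2}$ to the expectation in the statement. Since $q\leq\sqrt{bw}$, summing over addresses gives at most $4(6/w)^{d-1}(bw)^{d/2}$, which is the stated bound.
\end{proof}

\begin{theorem}\label{chains}
With the parameters of Equation~\eqref{parameters} and $\xi\leq1/2$, every $(r,s)$-protocol has advantage at most $2w\xi^m$ between a uniform chain with $Z_1=1$ and a uniform chain with $Z_1=-1$.
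\end{theorem}
\begin{proof}
By averaging over the coins, we may assume that the protocol is deterministic. Since $Z_1$ is a uniform sign, the advantage equals $\E|\E(Z_1\mid\text{transcript})|$. The history determines the transcript, so the advantage is at most $\E|\E(Z_1\mid\text{history})|$. By Lemmas~\ref{good}, \ref{shapes} and~\ref{oneshape}, this is at most
\[
w^{-t}+\frac{2w}{3}\sum_{d\geq m}\xi^d\leq w^{-t}+\frac{4w}{3}\,\xi^m.
\]
Finally, $w^{-t}\leq\xi^m$ because $\xi\geq1/w$ and $t\geq m$.
\end{proof}

\section{A lower bound for all cycle types}\label{sec:types}

We now turn a chain into a configuration whose type depends on $Z_1$ only. The signs $Z_2,\ldots,Z_w$ belong to the decoys that hide the first walk. They are random and unknown to both players, so they must have no effect on the type.

\subsection{Closing up the decoys}

Any two of the three perfect matchings of four points form a hamiltonian cycle, which is the fact behind the two forms of $2$-cycles in~\cite[Section 6]{grusea}. If a sign selects one of two matchings, then closing with the third produces a single cycle whatever the sign. The unsigned case needs eight points for the same effect.

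In each case, Table~\ref{tab:fibres} specifies a set $F$, an involution $\zeta$ of $F$, a perfect matching $\kappa^+$, its image $\kappa^-$ under $\zeta$, and a matching $\eta$ that misses two elements of $F$, called its \emph{ends}.

\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & \textbf{Signed case} & \textbf{Unsigned case}\\
\hline
$F$ & $1,2,3,4$ & $1,2,3,4,1',2',3',4'$\\
$\zeta$ & $(2\ 3)$ & $(1\ 2)(3\ 4)$\\
$\kappa^+$ & $12,\ 34$ & $11',\ 22',\ 33',\ 44'$\\
$\kappa^-$ & $13,\ 24$ & $12',\ 21',\ 34',\ 43'$\\
$\eta$ & $23$ & $1'3,\ 3'2,\ 2'4$\\
ends & $1,\ 4$ & $1,\ 4'$\\
\hline
\end{tabular}
\caption{The matchings used in the construction.}
\label{tab:fibres}
\end{table}

\begin{lemma}\label{decoy}
In both cases, $\kappa^+\cup\eta$ and $\kappa^-\cup\eta$ are hamiltonian paths of $F$ that join the two ends.
\end{lemma}
\begin{proof}
In the signed case, the paths are $(1,2,3,4)$ and $(1,3,2,4)$. In the unsigned case, they are $(1,1',3,3',2,2',4,4')$ and $(1,2',4,3',2,1',3,4')$.
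\end{proof}

To a chain, we associate the following graph on $\{0,\ldots,t\}\times[w]\times F$:
\begin{itemize}
\item for $i\in[t]$, the owner of layer $i$ joins $(i-1,u,f)$ to $(i,\pi_i(u),f)$ if $x_i(u)=1$, and to $(i,\pi_i(u),\zeta(f))$ if $x_i(u)=-1$;
\item for every $u$, Bob joins $(t,u,f)$ to $(t,u,\tilde f)$ whenever $\{f,\tilde f\}\in\kappa^+$;
\item for every $u\geq2$, Bob joins $(0,u,f)$ to $(0,u,\tilde f)$ whenever $\{f,\tilde f\}\in\eta$.
\end{itemize}
Each player can build his or her own edges. We call a path a \emph{segment} if its edges alternate between the players, and its first and last edges belong to Alice.

The edges of the first two kinds form disjoint segments with $2(t+1)$ points each, which we call \emph{strands}. A strand leaves a point $(0,u,f)$, climbs to level $t$, crosses an edge of $\kappa^+$, and comes back through the same arcs. The strands therefore pair the points $(0,u,\cdot)$ according to $\kappa^+$ if $Z_u=1$, and according to $\kappa^-$ if $Z_u=-1$. For $u\geq2$, Lemma~\ref{decoy} shows that the edges of the third kind join these strands into one segment, the $u$-th \emph{decoy}. It has $|F|(t+1)$ points, and its two endpoints do not depend on the chain.

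\subsection{Merging cycles}

A \emph{merge} replaces two parts of a partition (in the signed case) or three parts (in the unsigned case) with their sum.

\begin{lemma}\label{merge}
Let $t$ be odd, $k_0=4(t+1)$, $n\geq8k_0$ and $w=\lfloor n/(4k_0)\rfloor$. Let $\lambda$ be a partition of $n$ whose parts are all at least $k_0$, and let $\mu$ be obtained from $\lambda$ by a merge. If an $(r,s)$-protocol has advantage $a$ between $\D^\pm_\lambda$ and $\D^\pm_\mu$ (resp.\ $\D_\lambda$ and $\D_\mu$), then some $(r,s)$-protocol has advantage at least $a$ between uniform chains with $Z_1=1$ and with $Z_1=-1$.
\end{lemma}
\begin{proof}
Fix a configuration of type $\lambda$, known to both players and unsigned in the unsigned case. A cycle of length $L\geq k_0$ contains $\lfloor L/k_0\rfloor\geq L/(2k_0)$ disjoint segments with $2k_0$ points each, which we call \emph{blocks}. There are at least $2w$ blocks in all. We reserve one block in each of the cycles to be merged, and choose in the reserved blocks disjoint segments $P_j$ with $2(t+1)$ points each, as follows.
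\begin{enumerate}
\item In the signed case, we take $P_1$ in the first cycle and $P_2$ in the second. We label their endpoints $1,2$ and $3,4$ respectively.
\item In the unsigned case, we take $P_1$ in the first cycle, $P_2$ and $P_3$ in the second, and $P_4$ in the third. We label the even endpoint of $P_j$ with $j$, and its odd endpoint with $j'$.
\end{enumerate}
In both cases, the segments $P_j$ pair the labels according to $\kappa^+$. At least $2w-3\geq w-1$ blocks remain. In distinct remaining blocks, we choose segments $Q_2,\ldots,Q_w$ with $|F|(t+1)\leq2k_0$ points each.

We delete the points of all the chosen segments, and insert the graph of the chain, which has the same number of points. Each deleted endpoint was incident to an edge of Bob outside the chosen segments, and we reattach these edges. The endpoint labelled $f$ of a segment $P_j$ is replaced with $(0,1,f)$. The endpoints of $Q_u$ are replaced with those of the $u$-th decoy, the even one with $(0,u,1)$ in the unsigned case. Each player now holds a perfect matching of a fixed set of $2n$ points, and no communication has taken place.

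Replacing $Q_u$ with a decoy never changes the type. If $Z_1=1$, then the strands that start at the points $(0,1,\cdot)$ make the same connections as the segments $P_j$, and the type is $\lambda$. If $Z_1=-1$, they make the connections given by $\kappa^-$. In the signed case, this joins the two chosen cycles. In the unsigned case, exchanging the odd endpoints of $P_1$ and $P_2$ joins the first two cycles, and exchanging those of $P_3$ and $P_4$ joins the result to the third. The type is then $\mu$.

In the unsigned case, we declare $(i,u,f)$ even if $i$ is even and $f$ is unprimed, or if $i$ is odd and $f$ is primed, and odd otherwise. This does not depend on the chain, and every edge joins an even point to an odd point.

Finally, the players use public coins to relabel the points at random as in Lemma~\ref{relabel}, and run the given protocol. Its input has the uniform law of type $\lambda$ if $Z_1=1$, and of type $\mu$ if $Z_1=-1$. Its transcript is part of the new transcript, so the new advantage is at least $a$.
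\end{proof}

\subsection{Comparing two arbitrary types}

We can now prove our main result.

\begin{theorem}\label{main}
Let $r,s,m\geq1$, and let $\lambda$ and $\mu$ be partitions of $n$ whose parts are all at least $8m(r+1)$. Every $(r,s)$-protocol has advantage at most
\[
n^2\left(\frac{2^{26}\,r^8m^2\,s\log^2n}{n}\right)^{m/2}
\]
between $\D^\pm_\lambda$ and $\D^\pm_\mu$. The same bound holds between $\D_\lambda$ and $\D_\mu$ if the numbers of parts of $\lambda$ and $\mu$ have the same parity.
\end{theorem}
\begin{proof}
Let $Y$ be the quantity in parentheses. We may assume that $Y<1$. Set $t=2m(r+1)-1$, $k_0=4(t+1)=8m(r+1)$ and $w=\lfloor n/(4k_0)\rfloor$. Then $n\geq8k_0$, and
\[
w\geq\frac{n}{8k_0}\geq\frac{n}{128mr},\qquad q\leq11mrs\log n,\qquad b\leq11mrs\log^2n.
\]
It follows that $\xi^2\leq144\cdot64\,r^6\,b/w\leq Y/4$, and in particular that $\xi\leq1/2$. By Theorem~\ref{chains} and Lemma~\ref{merge}, the advantage across one merge is at most $2w\xi^m$, provided that all parts are at least $k_0$. We now connect $\lambda$ and $\mu$ through such types.
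\begin{enumerate}
\item In the signed case, each of them is reduced to $(n)$ by at most $n/k_0$ merges. The same holds in the unsigned case if the numbers of parts are odd.
\item In the unsigned case with even numbers of parts, each of them is reduced by at most $n/(2k_0)-1$ merges to a type $(n-j,j)$ with $k_0\leq j\leq n/2$. Both $(n-j,j)$ and $(n-k_0,k_0)$ are obtained by one merge from the type with parts $j$, $k_0$, $k_0$ and $n-j-2k_0\geq k_0$. We thus reach $(n-k_0,k_0)$ in at most $n/k_0$ steps.
\end{enumerate}
By the triangle inequality, the advantage is at most $(2n/k_0)\cdot2w\xi^m\leq n^2Y^{m/2}$.
\end{proof}

\begin{corollary}\label{size}
Let $\lambda$ and $\mu$ be partitions of $n$ whose parts are all at least $k$, and assume the parity condition in the unsigned case. Every $(r,s)$-protocol with advantage at least $1/4$ between the two types satisfies
\[
s\geq\frac{n^{1-64(r+1)/k}}{2^{36}\,r^8\log^4n}.
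\]
\end{corollary}
\begin{proof}
If $k<8(r+1)$, then the right-hand side is less than $1$. Otherwise, we apply Theorem~\ref{main} with $m=\min(\lfloor k/(8r+8)\rfloor,\lceil\log n\rceil)$, and obtain $Y\geq(4n^2)^{-2/m}\geq n^{-4/m}/16$. Either $m\geq k/(16r+16)$ or $m\geq\log n$, so $n^{-4/m}\geq n^{-64(r+1)/k}/16$. The bound follows since $m\leq2\log n$.
\end{proof}

\section{Special cases}

Corollary~\ref{size} applies directly to the two problems we started from.

\begin{corollary}\label{gap}
Every $(r,s)$-protocol for gap cycle counting or for the one-or-many cycles problem satisfies
\[
s=\Omega\bigl(n^{1-128r/k}/(r^8\log^4n)\bigr).
\]
Every $p$-pass streaming algorithm for either problem needs $\Omega(n^{1-192p/k}/(p^8\log^4n))$ bits of memory. Both bounds remain valid for unsigned configurations, provided that $4k$ divides $n$ in the first problem, and that $n/k$ is odd in the second.
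\end{corollary}

In particular, if $r\leq k/400$, then $r^8s\geq n^{1/2}$ for all large $n$, whatever the value of $k$. Any protocol therefore needs either $\Omega(k)$ rounds or $n^{\Omega(1)}$ bits. The following standard sampling argument (compare~\cite{verbin,assadi-n}) shows that the exponent has the right form.

\begin{proposition}\label{upper}
Let $k$ divide $n$, let $1\leq r\leq k$, and set $m=\lceil k/r\rceil$. There is an $(r+1,s)$-protocol with $s=O(n(k/n)^{1/m}\log n)$ that distinguishes $(k^{n/k})$ from every type with no part equal to $k$.
\end{proposition}
\begin{proof}
Each point is publicly marked, independently, with probability $\rho=\min(1,(3k/n)^{1/m})$. The players give up if more than $20\rho n$ points are marked, which happens with probability at most $1/10$. Alice announces her edge at each marked point, and each of the next $r-1$ messages extends each of these paths by one edge at both ends. The receiver of the $r$-th message also knows the next edge at both ends, and announces whether the edges he or she knows contain a cycle of length $k$.

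This never happens for the second type. For the first type, fix on each cycle $m$ edges of Alice, each $2r$ steps after the previous one, together with one endpoint of each. If these $m$ points are marked, then the whole cycle is known, because $2rm\geq2k$. The probability that this occurs for no cycle is $(1-\rho^m)^{n/k}\leq e^{-3}$. The total error is less than $1/3$.
\end{proof}

Since $1/m\geq r/(2k)$, the optimal message size for fixed $2\leq r\leq k$ is $n^{1-\Theta(r/k)}$, up to logarithmic factors.

\section{Applications: Estimating rearrangement distances}

We now return to permutations. Three distances from $\pi\in S_N^\pm$ to the identity can be expressed using $c(BG(\pi))$.

\begin{theorem}\label{distances}
\cite{yancopoulos,christie,hannenhalli} The double cut-and-join distance of $\pi$, its block-interchange distance (when $\pi$ is unsigned) and its signed reversal distance are respectively
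\begin{align*}
dcj(\pi)&=N+1-c(BG(\pi)),\\
bid(\pi)&=(N+1-c(BG(\pi)))/2,\\
srd(\pi)&=N+1-c(BG(\pi))+h(\pi)+f(\pi),
\end{align*}
where $h(\pi)$ is the number of hurdles of $\pi$ and $f(\pi)\in\{0,1\}$.
\end{theorem}

We need only one property of hurdles, which follows from their definition in~\cite{hannenhalli}. They are collections of cycles of length at least $2$, and all of them, with at most one exception, span pairwise disjoint intervals of positions in $\pi'$.

Let $N=2n-1$, and consider the following two perfect matchings of $\{0,\ldots,2n-1\}$:
\[
\gamma_A=\{\{2i,2i+1\}\mid0\leq i<n\},\qquad
\gamma_B=\{\{2i-1,2i\}\mid1\leq i<n\}\cup\{\{0,2n-1\}\}.
\]

\begin{lemma}\label{halves}
Given an unsigned configuration $(\alpha,\beta)$, Alice can compute the first $n$ entries and Bob the last $n-1$ entries of an unsigned permutation $\pi$ of $N$ elements, without communicating, so that $h(\pi)\leq2$ and
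\[
|c(BG(\pi))-c(\alpha\cup\beta)|\leq c(\alpha\cup\gamma_A)+c(\beta\cup\gamma_B).
\]
\end{lemma}
\begin{proof}
A \emph{switch} exchanges the odd endpoints of two edges of a matching. It changes the number of cycles of the union with any other perfect matching by at most $1$, and it joins two cycles when the two edges lie in different ones. With $c(\alpha\cup\gamma_A)-1$ switches, Alice obtains a matching $\tilde\alpha$ such that $\tilde\alpha\cup\gamma_A$ is hamiltonian. Bob obtains $\tilde\beta$ from $\beta$ and $\gamma_B$ in the same way.

For $0\leq x<2n$, name the ends of the grey edge $\{2x,2x+1\}$ as follows: $(x^A,x^B)=(2x+1,2x)$ if $x$ is even, and $(x^A,x^B)=(2x,2x+1)$ if $x$ is odd. Then $\overline{\delta_G}$ consists of a copy of $\gamma_A$ on the points $x^A$ and a copy of $\gamma_B$ on the points $x^B$. Let $\delta$ consist of the corresponding copies of $\tilde\alpha$ and $\tilde\beta$. Every edge of $\delta$ joins an even point to an odd point. Moreover, $c(\delta\cup\delta_G)=c(\tilde\alpha\cup\tilde\beta)$, and $\delta\cup\overline{\delta_G}$ has exactly two cycles, one known to each player.

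The points $1=0^A$ and $0=0^B$ lie in different cycles of $\delta\cup\overline{\delta_G}$. One last switch, which replaces the edges $\{1,u\}$ and $\{0,y\}$ of $\delta$ with $\{0,1\}$ and $\{u,y\}$, therefore makes that graph hamiltonian. By Lemma~\ref{hamiltonian}, we obtain the black edges of an unsigned permutation $\pi$. The sequence $\pi'$ consists of $0$, then Alice's cycle read from $1$ to $u$, then Bob's cycle read from $y$ to $2N+1$. Each player thus knows his or her entries, and counting switches gives the stated inequality.

The grey edge $\{0,1\}$ lies in a cycle of length $1$, and every other grey edge joins Alice's part of $\pi'$ to Bob's part. The intervals spanned by any two longer cycles therefore intersect, so $h(\pi)\leq2$.
\end{proof}

Verbin and Yu~\cite{verbin} treated such estimation problems for a single pass. We obtain the following trade-off, which holds even if the input is known to be unsigned.

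\begin{theorem}\label{genomes}
Let $N$ be odd and large enough, and let $N^{-1/2}\leq\varepsilon\leq1/16$. Consider an algorithm that makes $p$ passes over $\pi_1,\ldots,\pi_N$ with $s$ bits of memory. If it estimates one of $dcj(\pi)$, $bid(\pi)$ or $srd(\pi)$ within $\varepsilon N$ with probability at least $2/3$, then
\[
s=\Omega\bigl(N^{1-O(p\varepsilon)}/(p^8\log^4N)\bigr).
\]
\end{theorem}
\begin{proof}
Let $n=(N+1)/2$ and $k=\lfloor1/(16\varepsilon)\rfloor\geq1/(32\varepsilon)$. Let $M$ be the largest odd integer not exceeding $n/k$, so that $M\geq8\varepsilon N-2$. Take $\lambda=(n)$, and let $\mu$ be any partition of $n$ into $M$ parts, all at least $k$. Given a configuration drawn from $\D_\lambda$ or $\D_\mu$, the players apply Lemma~\ref{halves} and simulate the algorithm with a $(2p,s)$-protocol.

Under either law, each of $\alpha$ and $\beta$ is a uniform matching between even and odd points. Both $c(\alpha\cup\gamma_A)$ and $c(\beta\cup\gamma_B)$ are thus distributed as the number of cycles of a uniform permutation of $n$ elements, whose mean is the harmonic number $H_n$. By Markov's inequality, with probability at least $19/20$, we have $c(BG(\pi))\leq1+40H_n$ under $\D_\lambda$, and $c(BG(\pi))\geq M-40H_n$ under $\D_\mu$.

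By Theorem~\ref{distances} and the bound $h(\pi)+f(\pi)\leq3$, the corresponding ranges of the distance are separated by at least
\[
(M-80H_n-4)/2\geq4\varepsilon N-40H_n-3>2\varepsilon N.
\]
Comparing the estimate with a fixed threshold therefore identifies the type with probability at least $19/30$ under each law. The advantage exceeds $1/4$, and Corollary~\ref{size} completes the proof.
\end{proof}

These distances are $O(N)$, so the same bound holds for $(1+\varepsilon)$-approximations. For $dcj$ and $bid$, the threshold of order $1/\varepsilon$ passes in Theorem~\ref{genomes} is optimal. Indeed, $c(BG(\pi))$ is the sum over all grey edges of the inverse length of their cycle, and cycles longer than $2/\varepsilon$ contribute at most $\varepsilon(N+1)/2$ to it. It is therefore enough to sample $O(\varepsilon^{-2})$ grey edges and to follow their cycles for $O(1/\varepsilon)$ steps, one step per pass, using $O(\varepsilon^{-2}\log N)$ bits.

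\section{Conclusions}

We have shown that two players with short messages cannot tell apart any two cycle types without short cycles, unless they use a number of rounds proportional to the length of the shortest cycle. The only exception is the parity of the number of cycles in the unsigned case. This settles the order of growth of the number of rounds in gap cycle counting, and yields multi-pass lower bounds for three rearrangement distances. Several questions remain.

Our constants are not sharp. Proposition~\ref{upper} suggests that, for fixed $k$ and $r$, the exact exponent for $r$ messages followed by an answer is $1-1/\lceil k/r\rceil$. Our construction is unlikely to reach it, since several strands share each arc and since we sum the advantages of all the merges. Expanding the laws $\D^\pm_\lambda$ in zonal spherical functions, in the spirit of the enumeration in~\cite{grusea}, would treat all cycles at once and might avoid both losses. It would also be desirable to remove the factor $r^8$, which matters when $k$ is a power of $n$.

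The refinement of Section~\ref{sec:chains} relies on the inputs being independent and uniform on two sets once the history is known. This has no direct analogue for quantum messages. Does the same trade-off hold for them?

Finally, the transposition distance is bounded in terms of the cycles of the breakpoint graph, but is not determined by their number. It would be interesting to know whether estimating it is subject to the same limits.

\end{document}
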